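\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thr}{Theorem}
\newtheorem{lem}[thr]{Lemma}
\theoremstyle{definition}
\newtheorem{prob}[thr]{Problem}
\theoremstyle{remark}
\newtheorem{obs}[thr]{Observation}

\def\F{\mathcal{F}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\K{\mathcal{K}}
\def\RR{\mathcal{R}}
\def\T{\mathcal{T}}
\def\eps{\varepsilon}
\def\ee{\mathbf{e}}
\def\vv{\mathbf{v}}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\slope}{sl}

\begin{document}

\title[Extension complexity and the field]{Extension complexity of $0/1$ polytopes depends exponentially on the field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $0/1$ polytopes of dimension polynomial in $n$ that have extended formulations of polynomial size with real coefficients, while every extended formulation with rational coefficients has at least $2^n-2$ inequalities. Over any field $\F\subset\R$, the extension complexity of these polytopes equals, up to a polynomial factor, the degree of the extension of $\F$ by the square roots of the first $n$ primes.
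\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a polytope with rational vertices, and let $\F$ be a subfield of $\R$. An \textit{extended formulation} of $P$ over $\F$ is a system of linear equations and inequalities with coefficients in $\F$ whose solution set is mapped onto $P$ by a coordinate projection. The least possible number of inequalities is the \textit{extension complexity} $\xc(P,\F)$. By a theorem of Yannakakis~\cite{Yan}, this is the nonnegative rank, with respect to $\F$, of the slack matrix of $P$.

Cohen and Rothblum~\cite{CR} asked whether the nonnegative rank can change when the field is enlarged. Shitov~\cite{ShDep} showed that it can, with a matrix whose nonnegative rank is five over $\R$ and six over a certain number field. Examples separating $\Q$ from $\R$ followed in~\cite{CKMSW, ShCR}, and a universality theorem in~\cite{ShUni}. These arguments describe the factorizations of the smallest possible size. They do not tell whether irrational numbers are still needed when one is allowed, say, a polynomially larger factorization.

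It is the latter question that matters in combinatorial optimization. There, $P$ is a \textit{$0/1$ polytope}, that is, the convex hull of a set of $0/1$ vectors, and one wants to know if $P$ has a formulation of polynomial size. The theory of lower bounds is developed over the reals~\cite{FMPTdW}, whereas the input of a linear programming algorithm is rational. Rothvo\ss~\cite{Rot} pointed out that small formulations of $0/1$ polytopes were not known to be realizable with rational coefficients. He bypassed the difficulty by rounding, and he proved that a $0/1$ polytope with a small real formulation can be \textit{approximated} to any precision by small rational ones. We show that the exact version of this statement fails by an exponential margin.

Let $p_1,\ldots,p_n$ be the first $n$ primes. For a field $\F\subset\R$, we write
$$\Delta=\left[\F(\sqrt{p_1},\ldots,\sqrt{p_n}):\F\right].$$

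\begin{thr}\label{main}
There is a constant $c_0$ such that, for every sufficiently large $n$, there is a $0/1$ polytope $P$ with the following properties:

\noindent (I) $P$ lies in a space of dimension at most $n^{c_0}$;

\noindent (II) $\xc(P,\F)\leqslant n^{c_0}\Delta$ for every field $\F\subset\R$;

\noindent (III) $\xc(P,\F)\geqslant\Delta-2$ for every field $\F\subset\R$.

\noindent In particular, $\xc(P,\R)\leqslant n^{c_0}$ and $\xc(P,\Q)\geqslant 2^n-2$.
\end{thr}

So the class of $0/1$ polytopes with formulations of polynomial size depends on the field. The lower bound holds for rational coefficients of any length, and it shows that the coefficients of any polynomial-size formulation of $P$ generate a field of degree at least $2^n/n^{O(1)}$. Irrational coefficients are also known to help in \textit{integer} programming descriptions of lattice sets~\cite{AADH, AKW}, but that is a different measure, in which only the integer points of a polyhedron are prescribed.

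Several of our tools are borrowed. We add a small signed perturbation to a simple nonnegative matrix, as Hrube\v{s} does in~\cite{Hru}. Lemma~\ref{rank} ends with the method of partial derivatives~\cite{NW}, and the functional in Lemma~\ref{design} is built on Grigoriev's functional for the knapsack problem~\cite{Gri}. Lemma~\ref{lift} combines the sunflower approach to lifting theorems~\cite{LMMPZ} with a dimension count in the manner of Pitassi and Robere~\cite{PR}. We use the theorem of Yannakakis in the following form.

\begin{obs}\label{yan}
Let $V$ be a finite set of rational points, and let $P$ be its convex hull. Call an affine function \textit{valid} if it has rational coefficients and is nonnegative on $V$.

\noindent (a) There are $\xc(P,\F)+1$ nonnegative functions $V\to\F$ such that every valid function is, on $V$, their combination with nonnegative coefficients in $\F$.

\noindent (b) If every valid function lies, on $V$, in the real cone generated by $R$ fixed nonnegative functions $V\to\F$, then $\xc(P,\F)\leqslant R$.
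\end{obs}

\begin{proof}
For (a), lift every point of $V$ to a solution of the formulation over $\F$, take the slacks of the inequalities together with the constant $1$, and apply the Farkas lemma. For (b), describe $P$ by finitely many valid functions $g$. By the Carath\'eodory theorem, their coefficient vectors $v_g\geqslant0$ can be taken in $\F^R$. The system $g=\langle u,v_g\rangle$, $u\geqslant0$ is then a formulation of $P$.
\end{proof}

The proof of Theorem~\ref{main} takes Sections~2--6. In Section~2, we present a linear system with parameters whose low-rank solutions detect $\Delta$. In Section~3, we encode this system by linear forms in at most five variables each. Section~4 defines $P$ and gives item~(I), Section~5 proves item~(II), and Section~6 proves item~(III). Throughout, $n$ is large, a quantity is called \textit{polynomial} if it is at most $n^{O(1)}$, and it is \textit{moderate} if its absolute value is at most $2^{n^{O(1)}}$. The implied constants are absolute. We write $[\,\cdot\,]$ for the indicator of a condition.

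\section{A system that detects the field}

We set $\delta=2n$, take parameters $t=(t_0,\ldots,t_n)$ and $s=(s_0,\ldots,s_n)$, and write $\omega_i=s_0t_i-t_0s_i$. Consider the following linear equations in the unknowns $h_\mu$, $h'_\mu$, $G_{\mu\nu}=G_{\nu\mu}$, $E_{\mu i}$, $E'_i$, where $0\leqslant\mu,\nu\leqslant n$ and $1\leqslant i\leqslant n$:
\begin{align}
s_0^\delta h_\mu-t_0^\delta h'_\mu&=\textstyle\sum_i\omega_iG_{\mu i},\label{e1}\\
\delta s_0^{\delta-1}h_\mu-\textstyle\sum_\nu t_\nu G_{\mu\nu}&=\textstyle\sum_i\omega_iE_{\mu i},\label{e2}\\
G_{ii}&=p_iG_{00},\label{e3}\\
h_0-\textstyle\sum_it_iE'_i&=t_0^\delta.\label{e4}
\end{align}
Let $\alpha_0=1$, $\alpha_i=\sqrt{p_i}$, and $L(t)=\sum_\mu\alpha_\mu t_\mu$. We put $X=s_0L(t)$, $Y=t_0L(s)$, and $\Theta=(X^\delta-Y^\delta)/(X-Y)$. Since $X-Y=\sum_i\alpha_i\omega_i$, the system has the solution
\begin{equation}\label{sol}
\begin{gathered}
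h_\mu=\alpha_\mu L(t)^\delta,\qquad h'_\mu=\alpha_\mu L(s)^\delta,\qquad G_{\mu\nu}=\alpha_\mu\alpha_\nu\Theta,\\
E_{\mu i}=\alpha_\mu\alpha_iL(t)\,\frac{\delta X^{\delta-1}-\Theta}{X-Y},\qquad E'_i=\alpha_i\,\frac{L(t)^\delta-t_0^\delta}{L(t)-t_0}.
\end{gathered}
\end{equation}
All these expressions are polynomials of degree $O(n)$ in the four forms $t_0$, $s_0$, $L(t)$, $L(s)$. We now substitute $(t,s)=a-b$, where $a$ and $b$ run over the grid $\Gamma=\{0,\ldots,4^n-1\}^{2n+2}$, so every unknown becomes a $\Gamma\times\Gamma$ matrix.

\begin{lem}\label{rank}
Let $R\leqslant2^n$ and $u:\Gamma\to\F^R$. Assume that, for every unknown $U$, there is a map $v_U:\Gamma\to\F^R$, and that the values $U=\langle u(a),v_U(b)\rangle$ satisfy \eqref{e1}--\eqref{e4} for all $a,b\in\Gamma$. Then $R\geqslant\Delta$.
\end{lem}

\begin{proof}
Consider any linear system in $r$ unknowns whose coefficients are polynomials of degree at most $\delta$ in $b$, where $(r+1)\delta<4^n$. If it is solvable for every $b\in\Gamma$, then it is solvable over $\F(b)$. Indeed, otherwise the augmented matrix has a nonzero minor of order exceeding the generic rank of the coefficient matrix, and the degree of this minor is too small for it to vanish on $\Gamma$.

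We apply this to the system, with equations indexed by all $a\in\Gamma$, that is satisfied by the $O(n^2R)$ coordinates of the $v_U(b)$. So we may assume that the $v_U$ are rational functions. We then clear their denominators, compare the coefficients of the monomials in $b$, and apply the same argument to $u(a)$. Now $u$ and the $v_U$ are rational functions over $\F$, and \eqref{e1}--\eqref{e4} hold identically.

Choose a rational point $a^\circ$ at which all these functions are defined. Write $a=a^\circ+(t+t',s+s')$ and $b=a^\circ+(t',s')$, and expand the unknowns as power series. The equations are homogeneous both in $(t,t')$ and in $(s,s')$. Hence they remain true if we replace $h,h',G,E,E'$ by their components of bidegrees
$$(\delta,0),\quad(0,\delta),\quad(\delta-1,\delta-1),\quad(\delta-1,\delta-2),\quad(\delta-1,0),$$
respectively. Putting $s=t$ in~\eqref{e1}, we get $h_\mu(t,t')=h'_\mu(t,s')$, so $h_\mu$ is a form of degree $\delta$ in $t$ alone.

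Let $\partial_\nu=\partial/\partial t_\nu$. If we apply $\partial_i$ to~\eqref{e1} and put $s=t$, we obtain
$$G_{\mu\nu}|_{s=t}=t_0^{\delta-1}\partial_\nu h_\mu$$
for $\nu=i\geqslant1$. The same formula for $\nu=0$ follows from~\eqref{e2} and the Euler identity. The symmetry of $G$ and~\eqref{e3} now give $\partial_ih_0=\partial_0h_i$ and $\partial_ih_i=p_i\partial_0h_0$, and hence $\partial_i^2h_0=p_i\partial_0^2h_0$. Also, $\partial_0^\delta h_0=\delta!$ by~\eqref{e4}.

Consider the algebra $\F[X_1,\ldots,X_n]/(X_i^2-p_i)$ with its basis of squarefree monomials $X^I$, and the nonzero linear functional $\tau(X^I)=\partial_0^{\delta-|I|}\partial^Ih_0$. With $D_I=\partial_0^{n-|I|}\partial^I$, we have $D_ID_{I'}h_0=\tau(X^IX^{I'})$. The kernel of this bilinear form is a proper ideal, and every residue field of the algebra has degree $\Delta$ over $\F$. So the matrix $(D_ID_{I'}h_0)$ has rank at least $\Delta$. On the other hand, $h_0$ is the component of bidegree $(\delta,0)$ of $\langle u(a),v_{h_0}(b)\rangle$, and it depends on $a-b$ only. Letting $D_I$ act on the first $n+1$ coordinates of $a$ or $b$, we get
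$$(-1)^nD_ID_{I'}h_0=\langle D_Iu(a^\circ),D_{I'}v_{h_0}(a^\circ)\rangle,$$
so the rank is at most $R$.
\end{proof}

Next we remove the parameters from the coefficients. We set
$$k=2n(2n+2),\qquad d=8k,$$
and we denote by $x,y\in\{0,1\}^k$ the lists of binary digits of $a,b$. A \textit{switch} is one of the functions $1$, $x_l$, $1-x_l$, $y_l$, $1-y_l$.

\begin{lem}\label{switch}
There are polynomially many switches $\chi_\kappa$ and vectors $\ell_\kappa$, of polynomial length and with entries $0,\pm1$, such that the system
\begin{equation}\label{sys}
\textstyle\sum_\kappa C_\kappa\ell_\kappa=f,\qquad C_\kappa=0\text{ whenever }\chi_\kappa(x,y)=0,
\end{equation}
where $f=(1,0,\ldots,0)$, has the following properties.

\noindent (a) In every solution, certain fixed unknowns with switch $1$ satisfy \eqref{e1}--\eqref{e4}.

\noindent (b) There is a solution $C_\kappa(x,y)$ with moderate values in which every $C_\kappa$ is a polynomial of degree $O(n)$ in at most seven affine functions of $(x,y)$, with all coefficients in $\Q(\alpha)$.

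\noindent (c) Any $2d$ of the vectors $\ell_\kappa$ are linearly independent.

\noindent (d) For every $l$, the vector $f$ is a sum of vectors $\ell_\kappa$ with switches $x_l$ and $1-x_l$.
\end{lem}

\begin{proof}
We list the equations; the vectors $\ell_\kappa$ are the columns of their matrix. Switches are $1$ unless stated otherwise. We start with the unknowns of \eqref{e1}--\eqref{e4} and an unknown $O$. The first equation is $O=1$, and we multiply the right-hand side of~\eqref{e4} by $O$.

One homogeneous equation with coefficients $0,\pm1$ introduces a copy of an unknown, or a sum or difference of two unknowns. The equation $C=C'+C''$, where $C'$ and $C''$ have switches $x_l$ and $1-x_l$, forces $C'=x_lC$; similarly for $y_l$. By repeated doubling and addition, we can therefore multiply an unknown by an integer or by a coordinate of $a-b$. In this way we compute the monomial terms of \eqref{e1}--\eqref{e4} and impose these equations. Every new unknown is forced to be an old one times a monomial in at most two coordinates of $a-b$ times an affine function of $(x,y)$. So (a) holds, and (b) follows from~\eqref{sol}.

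For every $l$, we add unknowns $O_l,O_l'$ with switches $x_l,1-x_l$ and the equation $O_l=O'_l$, and we change the first equation to $O+\sum_lO_l=1$. These unknowns vanish in every solution, and their two columns sum to $f$. Finally, we replace every unknown by $2d+1$ copies with the same switch, use the first copy in the old equations, and equate consecutive copies. The columns of the copies sum to the old column, which gives (d). A linear dependence between the columns has equal coefficients on the copies of each unknown, which gives (c).
\end{proof}

From now on, $C_\kappa(x,y)$ denotes the solution in (b).

\section{Local forms}

For every coordinate $j=0,1,\ldots$ of the vectors $\ell_\kappa$, we take a \textit{block} of $N=10d$ variables and denote their sum by $w_j$. Thus $\langle f,w\rangle=w_0$. For every $\kappa$, we list the variables of all blocks $j$ with $\ell_{\kappa j}\neq0$, each multiplied by $\ell_{\kappa j}$. The \textit{entries} $\hat z_1,\ldots,\hat z_{T}$ of this list, $T=T_\kappa$, sum to $\langle\ell_\kappa,w\rangle$. We also give $\kappa$ its \textit{private} variables $r^+_{e,e'}$ and $r^-_{e,e'}$, where $1\leqslant e\leqslant T$ and $0\leqslant e'\leqslant T$. The \textit{local forms} of $\kappa$ are
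$$(r^+_{e,e'}-r^+_{e,e'-1})-(r^-_{e',e}-r^-_{e',e-1})\quad\text{and}\quad2\hat z_e-(r^+_{e,T}-r^+_{e,0})+(r^-_{e,T}-r^-_{e,0}),$$
where $1\leqslant e,e'\leqslant T$. Their sum is $2\langle\ell_\kappa,w\rangle$. Denoting the list of all block and private variables by $z=(z_1,\ldots,z_m)$, we get from~\eqref{sys} that
\begin{equation}\label{ident}
2w_0(z)=\sum_\kappa C_\kappa(x,y)\sum_{\varphi\text{ of }\kappa}\varphi(z)
\end{equation}
for all $x,y$, where the inner sum is over the local forms of $\kappa$.

For a set $S$ of indices $\kappa$, let $Z_S$ be the set of all $z\in\{\pm1\}^m$ at which the local forms of all $\kappa\in S$ vanish. Points of $Z_S$ can be produced as follows. Choose the signs in the blocks so that $w=0$. For every $\kappa\in S$, match the positive entries of its list with the negative ones, and set
\begin{equation}\label{priv}
r^{\pm}_{e,e'}=1\text{ if $\hat z_e=\pm1$ and $e$ has a partner in $\{1,\ldots,e'\}$},
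\end{equation}
and $r^\pm_{e,e'}=-1$ otherwise. The other private variables are arbitrary.

For $I\subset\{1,\ldots,m\}$ and $Z\subset\{\pm1\}^m$, we denote by $Z^I$ the set of all points of $\{\pm1\}^m$ that agree on $I$ with some point of $Z$. The \textit{degree} of a function on $\{\pm1\}^m$ is that of its multilinear polynomial.

\begin{lem}\label{design}
There is a linear map $D$ from the $\F$-valued functions of degree at most $d$ on $\{\pm1\}^m$ to vectors over $\F$ such that $D(w_0)=f$ and the following holds. If $|I|\leqslant d$ and $g$ vanishes on $Z_S^I$, then $D(g)$ is a linear combination of at most $d$ vectors $\ell_\kappa$ with $\kappa\in S$.
\end{lem}

\begin{proof}
A \textit{state} specifies the signs of some block variables and, for each $\kappa$, the \textit{fates} of some entries whose signs are specified. Namely, it contains $s_\kappa$ disjoint pairs of partners, each consisting of a positive and a negative entry, and it declares $t_\kappa$ further positive entries to be \textit{single}. Suppose that it has $a_j$ plus signs and $b_j$ minus signs in the $j$th block. Taking indeterminates $\zeta=(\zeta_j)$, we define the \textit{weight} of the state as
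$$\prod_j\frac{\left(\frac{N+\zeta_j}2\right)_{a_j}\left(\frac{N-\zeta_j}2\right)_{b_j}}{(N)_{a_j+b_j}}\ \prod_\kappa\frac{(\langle\ell_\kappa,\zeta\rangle)_{t_\kappa}}{(n^+_\kappa)_{s_\kappa+t_\kappa}},\qquad n^\pm_\kappa=\frac{T_\kappa\pm\langle\ell_\kappa,\zeta\rangle}2,$$
where $(X)_a=X(X-1)\cdots(X-a+1)$.

We claim that the total weight is preserved when a state is split according to the answers to one more question. If we ask for a new sign in the $j$th block, the weight is multiplied by
$$\frac{(N+\zeta_j)/2-a_j}{N-a_j-b_j}\qquad\text{or}\qquad\frac{(N-\zeta_j)/2-b_j}{N-a_j-b_j},$$
and these factors sum to $1$. Now we ask for the unknown fate of an entry of known sign; an answer naming a partner also fixes the sign of the partner. Every answer brings the factor $1/(n_\kappa^+-s_\kappa-t_\kappa)$. A partner whose sign was unknown brings, in addition, one of the two factors above, and the $j$th block has $N-a_j-b_j$ such candidates. Therefore, for a negative entry, the additional factors (equal to $1$ for partners of known sign) sum to $n^+_\kappa-s_\kappa-t_\kappa$. For a positive entry, they sum to $n^-_\kappa-s_\kappa$, and the answer `single' adds $\langle\ell_\kappa,\zeta\rangle-t_\kappa$, which gives the same total. This proves the claim.

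Let $|I|\leqslant2d$. For every block variable in $I$ we ask for its sign, and for every private variable $r^\pm_{e,e'}$ in $I$ we ask for the sign and the fate of $e$. Let $\Sigma(I)$ be the set of resulting states. Each of them determines the variables in $I$ by~\eqref{priv}, has at most $4d$ signs, and has $s_\kappa+t_\kappa\leqslant2d$. In particular, the weights are defined at $\zeta=0$. For a function $g$ of the variables in $I$, let $\mathbb{E}g$ be the weighted sum of its values over $\Sigma(I)$. By the claim, this does not change when $I$ is enlarged. Thus, expanding in monomials, we can extend $\mathbb{E}$ linearly to all functions of degree at most $2d$. We define $D(g)$ as the gradient of $\mathbb{E}g$ at $\zeta=0$. Since $\mathbb{E}w_0=\zeta_0$, we have $D(w_0)=f$.

Assume that $g$ vanishes on $Z_S^I$. Then $g=g\cdot[z\notin Z_S^I]$. Expanding the first factor in monomials, we see that $\mathbb{E}g$ is a linear combination of weights of states, each of which extends a state $\sigma\in\Sigma(I)$ that agrees on $I$ with no point of $Z_S$. Such a $\sigma$ has $t_\kappa>0$ for some $\kappa\in S$. Indeed, otherwise we could complete its signs so that $w=0$, as $4d\leqslant N/2$, and then complete the matchings to get a point of $Z_S$. This $\kappa$ has a private variable in $I$, so it is one of at most $d$ indices. The weight of any extension of $\sigma$ has the factor $\langle\ell_\kappa,\zeta\rangle$, and hence its gradient at $0$ is a multiple of $\ell_\kappa$.
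\end{proof}

\section{The polytope $P$}

We choose primes $p\in(m,2m]$ and $q\in[m^6,2m^6]$. For $1\leqslant i\leqslant m$ and $1\leqslant l\leqslant k$, let $\theta_{il}\in\{0,\ldots,p-1\}$ be the residue of $i^{l-1}$. Any $k$ rows of $\theta$ are linearly independent modulo $p$, and hence over $\R$.

Let $\Pi$ be the affine plane over the field with $q$ elements. For distinct $\pi,\pi'\in\Pi$, we denote by $\slope(\pi,\pi')\in\{0,\ldots,q\}$ the slope of the line through them, with $q$ standing for vertical lines. We also identify $\Pi$ with $\{0,\ldots,q^2-1\}$ in an arbitrary way. For $\xi\in\Pi^m$, the $k$ integers
\begin{equation}\label{checks}
\theta_{1l}\xi_1+\ldots+\theta_{ml}\xi_m,\qquad 1\leqslant l\leqslant k,
\end{equation}
lie in $[0,q^3)$. We fix their most frequent list of values, and let $\Xi$ be the set of all $\xi$ giving these values. The density of $\Xi$ in $\Pi^m$ is at least $q^{-3k}$. We set
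$$\A=\{0,1\}^k\times\Xi.$$
Elements $c=(x,\xi)$ of $\{0,1\}^k\times\Pi^m$ are called \textit{words}. A word has $k+m$ coordinates, and $\dist$ denotes the Hamming distance between words.

We consider real arrays $\eta=(\eta_{i\pi l})$, where $(i,\pi)\in\{1,\ldots,m\}\times\Pi$ is called a \textit{cell} and $0\leqslant l\leqslant k$. We write $\eta[\xi]=(\eta_{i\xi_i0})_{i}\in\R^m$. We now define a family of \textit{features} $\beta_\tau$, $\tau\in\T$, which are $0/1$ functions of a word, and a family of \textit{rules}. A rule consists of one or two features and an integer linear form $\langle\rho,\eta\rangle$.

\smallskip

\noindent (1) Every cell gives the feature $\beta_{i\pi}=[\xi_i=\pi]$. For every $i$, every pair $\pi\neq\pi'$, and every cell $(i',\pi'')$, there is a rule with the features $\beta_{i\pi},\beta_{i\pi'}$ and the form
$$\textstyle\sum_{l=1}^k\theta_{il}\,\eta_{i'\pi''l}-\slope(\pi,\pi')\,\eta_{i'\pi''0}.$$

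\noindent (2) Let $\tau$ consist of an index $\kappa$, a local form $\varphi$ of $\kappa$, and a point $\pi_i\in\Pi$ for every variable $z_i$ of $\varphi$. The feature $\beta_\tau$ is the product of the indicators $[\xi_i=\pi_i]$, multiplied by $\chi_\kappa$ if this switch depends on $x$. Let $\varphi_{\tau l}$ be the value of $\varphi$ at $z_i=\eta_{i\pi_il}$. There is a rule with the single feature $\beta_\tau$. Its form is $\varphi_{\tau l}$ if $\chi_\kappa=y_l$, it is $\varphi_{\tau0}-\varphi_{\tau l}$ if $\chi_\kappa=1-y_l$, and it is $\varphi_{\tau0}$ otherwise.

\smallskip

There are polynomially many features and rules. Let $\RR$ be the cone of all pairs $(\lambda,\eta)$ with $\lambda\in\R_+^\T$ such that, for every rule, $|\langle\rho,\eta\rangle|$ is at most the sum of $\lambda_\tau$ over the features of this rule. Such a pair defines the functions
$$\Lambda=\sum_\tau\lambda_\tau\beta_\tau,\qquad H_\eps=\Lambda+\eps\,w_0(\eta[\xi])$$
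on $\A$. We call the pair \textit{split} if there is $y^*\in\R^k$ such that $\eta_{i\pi l}=y^*_l\eta_{i\pi0}$ for all cells and all $l\geqslant1$.

An \textit{$r$-test} is the indicator that at most $r$ given coordinates of a word take given values. Let $\K_0$ be the cone of functions on $\A$ generated by all products $J\cdot(1+\psi)$, where $J$ is a $6$-test and $\psi(x)$ is a scalar multiple of some $C_\kappa(x,y)$, with $y$ fixed, such that $\max|\psi|\leqslant5^{-n}$. We write $g\succeq g'$ if $g-g'\in\K_0$. Note that $g\succeq0$ for every nonnegative function $g$ of at most six coordinates.

\begin{lem}\label{cone}
There is $\eps_0>0$, with $1/\eps_0$ moderate, such that the following holds for all $\eps\in(0,\eps_0]$ and $(\lambda,\eta)\in\RR$.

\noindent (a) If the pair is split, then $H_\eps\succeq0$.

\noindent (b) In general, $H_\eps$ is the sum of an element of $\K_0$ and at most $\dim\RR$ functions of the form $\nu\,(2^n\dist(\cdot,c^*)-1)$, where $\nu\geqslant0$ and $c^*$ is a word.
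\end{lem}

\begin{proof}
(a) Let $y_l=[y_l^*\geqslant1/2]$. By~\eqref{ident}, we have
$$H_\eps=\sum_{i,\pi}\lambda_{i\pi}\beta_{i\pi}+\sum_{\tau\text{ as in (2)}}\beta_\tau\left(\lambda_\tau+\frac\eps2\,\varphi_{\tau0}\,C_\kappa(x,y)\right).$$
If the switch $\chi_\kappa$ depends on $y$, then either $C_\kappa(\cdot,y)=0$ or $\chi_\kappa(y^*)\geqslant1/2$. So the rule of $\tau$ gives $|\varphi_{\tau0}|\leqslant2\lambda_\tau$ whenever $C_\kappa(\cdot,y)\neq0$. It remains to use that the values of $C_\kappa$ are moderate.

(b) By Cramer's rule, $\RR$ is generated by integer vectors with entries bounded by a moderate number $K$. In view of (a) and the Carath\'eodory theorem, it suffices to take one such generator that is not split and to represent $H_\eps$ with one function of the indicated form. The numbers $K_1,K_2$ below are moderate and independent of $\eps$ and of the generator.

Call $i$ \textit{loose} if $\lambda_{i\pi}=0$ for two different points $\pi$. In this case, the rules (1) show that $\sum_l\theta_{il}\eta_{i'\pi''l}$ equals $\eta_{i'\pi''0}$ times a number that is the same for all cells. If $k$ indices were loose, the pair would be split. So there is a set $I$ of $k$ indices containing all loose ones. For every $i\notin I$, choose $\xi^*_i$ such that $\lambda_{i\pi}\geqslant1$ for all $\pi\neq\xi_i^*$. Then
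$$\Lambda\succeq\textstyle\sum_{i\notin I}[\xi_i\neq\xi^*_i].$$
There are unique real numbers $\xi^*_i$, $i\in I$, with which $\xi^*$ gives the prescribed values of~\eqref{checks}. For every $i\in I$, we have on $\A$ an identity
$$o\,(\xi_i-\xi^*_i)=\textstyle\sum_{i'\notin I}o_{i'}(\xi_{i'}-\xi_{i'}^*)$$
with moderate integer coefficients and $o\neq0$. If $\pi\neq\xi^*_i$, then on the words of $\A$ with $\xi_i=\pi$ both sides are equal to one nonzero integer. Multiplying the identity by $\pm[\xi_i=\pi]$, we get $[\xi_i=\pi]\preceq\sum_{i'}q^2|o_{i'}|\,[\xi_{i'}\neq\xi^*_{i'}]$. Hence the function $\Phi=\sum_{i=1}^m[\xi_i\neq\xi_i^*]$ satisfies $\Phi\preceq K_1\Lambda$.

If some $\xi_i^*$ is not in $\Pi$, then $1\preceq K_1\Lambda$. Since $w_0(\eta[\xi])\succeq-NK$, we get $H_\eps\succeq0$. So let $\xi^*\in\Pi^m$ and $z^*=\eta[\xi^*]$. We have
$$w_0(\eta[\xi])\succeq w_0(z^*)-2K\Phi,$$
and again $H_\eps\succeq0$ if $w_0(z^*)=0$.

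Suppose that $w_0(z^*)\neq0$. By Lemma~\ref{switch}(d), for every $l$ there is an index $\kappa$ with switch $x_l$ or $1-x_l$ that has a local form not vanishing at $z^*$. This form and the points $\xi^*_i$ give a feature $\beta_\tau$ with $\lambda_\tau\geqslant1$. Let $x_l^*$ be the value of $x_l$ at which the switch vanishes. Then $\beta_\tau\succeq[x_l\neq x^*_l]-\Phi$. Summing over $l$, we obtain $\dist(\cdot,c^*)\preceq K_2\Lambda$ for $c^*=(x^*,\xi^*)$. Therefore,
$$H_\eps\succeq(1/K_2-2\eps K)\dist(\cdot,c^*)-\eps NK,$$
and we can take $\nu=\eps NK$. All our requirements on $\eps$ hold if $1/\eps$ exceeds a moderate number.
\end{proof}

Now we realize $\RR$ and the small number $\eps$ with $0/1$ vectors. We fix a polynomial integer $T_0\geqslant1$ such that $\eps=1/(2^{T_0+1}-1)$ satisfies $|\T|\eps\leqslant\eps_0$. We consider integer vectors whose coordinates are called \textit{counters}. There is a \textit{main} counter for every coordinate of $\eta$. Further, every \textit{output cell}, that is, a cell $(i,\pi)$ with $z_i$ in the block $0$, has $T_0$ counters of its own. Let $\ee_1,\ldots,\ee_{T_0}$ be their unit vectors, and let $\ee$ be that of the main counter $(i,\pi,0)$. The \textit{steps} of this cell are
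$$\ee_1,\quad\ee_2-2\ee_1,\quad\ldots,\quad\ee_{T_0}-2\ee_{T_0-1},\quad-\ee-2\ee_{T_0}.$$
Taking them with weights proportional to $1,1/2,\ldots,2^{-T_0}$, we see that
\begin{equation}\label{steps}
-\eps\ee\text{ is a convex combination of the steps, with positive weights.}
\end{equation}

Let $\B_0$ be the set of all pairs $(\beta,\vv)$ obtained as follows. The vector $\beta\in\{0,1\}^\T$ is arbitrary. The vector $\vv$ is a sum containing one step of every output cell with $\beta_{i\pi}=1$ and, optionally, one vector $\pm\rho$ of a rule all of whose features are equal to $1$ in $\beta$. The coordinates of $\vv$ are bounded by $\Omega=q+2$ in absolute value.

Let $W$ be the number of counters plus $\dim\RR$, and let $M=2\Omega(W+q^3+1)$. To form the \textit{signature} of a word, we write each of its coordinates in binary with a fixed number of digits, and we replace every digit $o$ by $M$ copies of the pair $(o,1-o)$. Let $2M'$ be the length of a signature. We give every counter a separate string of $2M'$ bits, and define the \textit{value} of such a string as its number of ones minus $M'$. For a list $\gamma$ of these strings, $\val(\gamma)$ is the vector of their values. We set
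$$\B=\{(\beta,\gamma):(\beta,\val(\gamma))\in\B_0\}.$$
We identify $c\in\A$ with the $0/1$ vector $(\beta(c),\gamma(c))$, in which $\beta(c)$ lists the features of $c$ and every string in $\gamma(c)$ is the signature of $c$. Note that $\val(\gamma(c))=0$. Finally, we define
$$P=\mathrm{conv}(\A\cup\B).$$
All the parameters $m,q,T_0,W,M$ are polynomial, so item~(I) of Theorem~\ref{main} holds.

\section{The upper bound}

The convex hull of $\B$ has a rational formulation of polynomial size. Indeed, the strings of a given value are the vertices of a hypersimplex. Once the optional vector $\pm\rho$ is chosen, the remaining conditions are independent for different output cells. So the corresponding part of $\B$ is a Cartesian product of sets, each being a union of polynomially many products of single-bit sets and vertex sets of hypersimplices. By a theorem of Balas~\cite{Bal}, the convex hull of a union of polytopes with rational formulations of sizes $R_i$ has a rational formulation of size $\sum(R_i+1)$, and the assertion follows.

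By Observation~\ref{yan}, it is now enough to find $n^{O(1)}\Delta$ nonnegative functions $\A\to\F$ whose cone contains the restriction to $\A$ of every valid function of $P$. (The generators for $\A$ and for $\B\setminus\A$ are then extended by zeros.)

\begin{lem}\label{one}
If an affine function $g$ is nonnegative on $\B$, then on $\A$ we have
$$g=g_0+\nu\left(q^3\dist(\cdot,c^*)-1\right)$$
for some $g_0\in\K_0$, $\nu\geqslant0$, and some word $c^*$.
\end{lem}

\begin{proof}
We write $g=g'(\beta)+\sum_jg_j(\gamma_j)$, where $g_j$ is a linear form in the string of the $j$th counter. This string consists of $M'$ pairs of bits, and each pair has a lower and a higher coefficient in $g_j$. Let $\mu_j$ be the sum of the lower coefficients. Let $\eta_j$ be the $\Omega$th largest lower coefficient, let $\eta'_j$ be the $\Omega$th smallest higher one, and put $\nu_j=\Omega\max(\eta_j'-\eta_j,0)$.

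Start with the string that has ones at the lower coefficients. To reach a value $v$ with $|v|\leqslant\Omega$, we either add ones at the $v$ smallest higher coefficients or remove the ones at the $|v|$ largest lower coefficients. This gives a string with $g_j\leqslant\mu_j+\nu_j+\eta_jv$. Therefore, the affine function
$$\tilde g(\beta,\vv)=g'(\beta)+\textstyle\sum_j(\mu_j+\nu_j+\eta_j\vv_j)$$
is nonnegative on $\B_0$.

In all but at most $2\Omega$ pairs, the two coefficients differ by at least $\nu_j/\Omega$. So, for every digit of a word, at least $M/2-\Omega$ of its copies have such a difference and favor the same value of the digit. For each coordinate of a word, at most one value has all its digits favored. Hence there is a word $c_j$ such that $g_j\succeq\mu_j+\nu_j(W+q^3)\dist(\cdot,c_j)$ on $\A$, and we get
\begin{equation}\label{sig}
g\succeq\tilde g(\beta(\cdot),0)+\textstyle\sum_j\nu_j\left((W+q^3)\dist(\cdot,c_j)-1\right).
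\end{equation}

Let $\eta$ be the array of the numbers $\eta_j$ at the main counters, and let
$$\phi(\beta)=\tilde g(\beta,0)-\eps\textstyle\sum\eta_{i\pi0}\beta_{i\pi},$$
where the sum is over the output cells. Averaging over the steps as in~\eqref{steps}, we see that $\phi\geqslant0$ on $\{0,1\}^\T$, and that $\phi\geqslant|\langle\rho,\eta\rangle|$ whenever the features of a rule are equal to $1$. We can write
$$\phi=\phi_0+\textstyle\sum_\tau\left(\phi_\tau^+\beta_\tau+\phi^-_\tau(1-\beta_\tau)\right)$$
with nonnegative coefficients and $\phi_\tau^+\phi_\tau^-=0$. The minimum of $\phi$ with some features set to $1$ is $\phi_0$ plus the sum of the corresponding $\phi_\tau^+$. So, with $\lambda_\tau=\phi_0+\phi^+_\tau$, we have $(\lambda,\eta)\in\RR$. Also, $|\T|\,\phi(\beta(\cdot))\succeq\Lambda$, which means that $|\T|\,\tilde g(\beta(\cdot),0)\succeq H_{|\T|\eps}$.

Since $W+q^3\leqslant2^n$, Lemma~\ref{cone}(b) and~\eqref{sig} show that $g$ is an element of $\K_0$ plus at most $W$ functions of the form $\nu'((W+q^3)\dist(\cdot,c')-1)$. We merge those with equal words $c'$, and let $(\nu,c^*)$ be the pair with the largest coefficient. For $c'\neq c^*$, we have $\dist(\cdot,c')+\dist(\cdot,c^*)\succeq1$, so each of the other functions is $\succeq-\nu\dist(\cdot,c^*)$. The lemma follows.
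\end{proof}

Consider all functions of $x$ of the form
$$C_\kappa(x_1,\ldots,x_l,x^*_{l+1},\ldots,x_k^*,y),$$
where $\kappa,l,x^*,y$ are fixed. By Lemma~\ref{switch}(b), such a function is a polynomial of degree $O(n)$ in at most seven linear forms that depend only on $\kappa$ and $l$. So they all lie in the span of polynomially many functions with values in $\Q(\alpha)$. Expanding these values in a basis of $\F(\alpha)$ over $\F$, we find a real space $\mathcal U$ that contains all of them and the constants, is spanned by $\F$-valued functions, and has dimension $r\leqslant n^{O(1)}\Delta$.

We choose points $x^1,\ldots,x^r$ that maximize the absolute value of the determinant of the values of a basis of $\mathcal U$. By Cramer's rule, the basis $\psi^1,\ldots,\psi^r$ dual to these points is $\F$-valued and satisfies $|\psi^i|\leqslant1$. Since $\psi=\sum_i\psi(x^i)\psi^i$ for $\psi\in\mathcal U$, the function $1+\psi$ lies in the cone of the functions $1\pm\psi^i$ whenever $\max|\psi|\leqslant1/r$.

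Let $\K$ be the cone generated by the products $J\cdot(1\pm\psi^i)$, where $J$ is a $7$-test. It has $n^{O(1)}\Delta$ generators, all nonnegative and $\F$-valued. As $4r\leqslant5^n$, it contains $\K_0$. The following lemma completes the proof of item~(II).

\begin{lem}
Every valid function $g$ of $P$, restricted to $\A$, belongs to $\K$.
\end{lem}

\begin{proof}
We take $g_0,\nu,c^*=(x^*,\xi^*)$ as in Lemma~\ref{one}, assume that $\nu>0$, and write $\dist$ for $\dist(\cdot,c^*)$. If $\xi^*\notin\Xi$, then one of the sums $\sum_i\theta_{il}(\xi_i-\xi_i^*)$ is a nonzero integer constant on $\A$. This gives $1\preceq q^3\dist$, and so $g\in\K_0$.

If $\xi^*\in\Xi$, then $g(c^*)\geqslant0$, so $\vartheta=\nu/g_0(c^*)$ lies in $(0,1]$. We have
$$g=(1-\vartheta)g_0+\vartheta\left(g_0-g_0(c^*)+q^3g_0(c^*)\dist\right).$$
By linearity, it suffices to prove that $u-u(c^*)+2u(c^*)\dist\in\K$ for every generator $u=J\cdot(1+\psi)$ of $\K_0$. This is clear if $J(c^*)=0$. Otherwise, $u(c^*)\geqslant1/2$, and the function in question equals
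$$J\cdot\left(\psi-\psi(x^*)+u(c^*)\dist\right)+u(c^*)(1-J)\dist+u(c^*)\left(\dist-(1-J)\right).$$
The last two terms are nonnegative combinations of $7$-tests. For the first one, we write $\psi-\psi(x^*)=\sum_l\psi_l$, where
$$\psi_l=\psi(x_1,\ldots,x_l,x^*_{l+1},\ldots,x_k^*)-\psi(x_1,\ldots,x_{l-1},x^*_l,\ldots,x_k^*).$$
The function $\psi_l$ lies in $\mathcal U$, is bounded by $2\cdot5^{-n}\leqslant u(c^*)/r$, and vanishes if $x_l=x_l^*$. Thus the first term is the sum of the functions $J\cdot[x_l\neq x^*_l](u(c^*)+\psi_l)$ and $u(c^*)J\cdot[\xi_i\neq\xi^*_i]$, all of which are in $\K$.
\end{proof}

\section{The lower bound}

A \textit{box} is a product $L_1\times\ldots\times L_m$ of lines of $\Pi$. A \textit{table} of this box is a choice of signs $\eta_{i\pi}=\pm1$ for all $i$ and $\pi\in L_i$. For $\xi$ in the box, we write $\eta[\xi]=(\eta_{i\xi_i})_i$ as before. A triple $(X,Y,Z)$, consisting of a subset of the box, a set of tables, and a subset of $\{\pm1\}^m$, is called \textit{avoiding} if $\eta[\xi]\notin Z$ for all $\xi\in X$ and $\eta\in Y$.

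\begin{lem}\label{lift}
Suppose we are given a box, at most $4^k$ avoiding triples, and at most $4^k$ functions $v_j$ from the tables to $\F$. For all $\xi$ in the box, except a fraction at most $2\cdot4^kq^{-d/2}$, there is an $\F$-valued function $\omega$ on the tables such that, with
$$\bar v(z)=\sum_{\eta:\ \eta[\xi]=z}\omega(\eta)v(\eta),$$

\noindent (a) $\bar1=1$, and every $\bar v_j$ has degree at most $d$;

\noindent (b) for every given triple with $\xi\in X$, there is a set $I$ with $|I|\leqslant d$ such that $\eta[\xi]\notin Z^I$ for all $\eta\in Y$ with $\omega(\eta)\neq0$.
\end{lem}

\begin{proof}
We cut each set $X$ into \textit{pieces}. As long as the remaining part $X'$ has more than $q^{m-d/2}$ elements, we take an inclusion-maximal set $I$ such that a fraction at least $q^{-|I|/2}$ of the elements of $X'$ have the same restriction to $I$. These elements form a piece, and we remove them. Since $q^{-|I|/2}|X'|\leqslant q^{m-|I|}$, we have $|I|<d$. By maximality, fixing any $e$ further coordinates leaves a fraction at most $q^{-e/2}$ of the piece. The elements of $X$ that are in no piece are declared exceptional.

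Fix a piece and a point $z\in\{\pm1\}^m$, and let $\eta$ be a uniformly random table. For every $\xi'$ in the piece, consider the event that $\eta[\xi']$ agrees with $z$ outside $I$. Janson's inequality~\cite[Theorem~2.14]{JLR} says that none of these events occurs with probability at most $\exp(-\mu^2/(2\bar\mu))$. Here $\mu$ is the sum of their probabilities, and $\bar\mu$ is the sum of the joint probabilities over all ordered pairs of events, possibly equal, that involve a common cell. Two events with $e$ common cells have joint probability $2^e$ times the product of their probabilities, so
$$\frac{\bar\mu}{\mu^2}\leqslant\sum_{e\geqslant1}\binom me2^eq^{-e/2}\leqslant\frac{4m}{\sqrt q}\leqslant\frac4{m^2}.$$
Let $G$ be the set of tables for which some event occurs for every piece and every $z$. The density of its complement is at most $4^kq^m2^m\exp(-m^2/8)<2^{-m}$.

Condition (b) holds for every non-exceptional $\xi$ and every $\omega$ supported in $G$, with $I$ taken from the piece containing $\xi$. Indeed, if $\eta\in Y\cap G$ and $\eta[\xi]$ agrees on $I$ with $z\in Z$, then $\eta[\xi']=z$ for some $\xi'$ in this piece, which is impossible.

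A nonzero multilinear polynomial of degree at most $m$ is nonzero on a fraction at least $2^{-m}$ of the cube. So the monomials $\eta^{\xi,I}=\prod_{i\in I}\eta_{i\xi_i}$, counted without repetitions, are linearly independent on $G$. We write $\eta^\xi$ if $|I|=m$. Let $V$ be the $\F$-space of functions on $G$ spanned by all $\eta^{\xi,I}$ with $|I|<m$ and all $v_j\eta^{\xi,I}$ with $|I|<m-d$. The number of $\xi$ with $\eta^\xi\in V$ does not exceed the number of generators of the second kind, which is at most
$$4^k\sum_{e>d}\binom me q^{m-e}\leqslant4^kq^{m-d/2}.$$
We declare these $\xi$ exceptional as well. For any other $\xi$, there is $\omega_0:G\to\F$ that is orthogonal to $V$ and satisfies $\sum\omega_0(\eta)\eta^\xi=1$. With $\omega=2^m\omega_0\eta^\xi$, expanding $2^m[\eta[\xi]=z]=\prod_i(1+z_i\eta_{i\xi_i})$ gives
$$\bar v(z)=\sum_I\Big(\sum_{\eta\in G}\omega_0(\eta)v(\eta)\eta^{\xi,I}\Big)\prod_{i\notin I}z_i,$$
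and (a) follows.
\end{proof}

We now describe the valid functions to which the lemma will be applied. For $y\in\{0,1\}^k$, a \textit{$y$-box} is a box in which every $L_i$ has slope $\sum_l\theta_{il}y_l$; this integer is less than $q$. The $y$-boxes form a partition of $\Pi^m$.

Given $y$, a $y$-box, and its table, we let $\eta_{i\pi0}$ be the entry of the table if $\pi\in L_i$ and $0$ otherwise, and we put $\eta_{i\pi l}=y_l\eta_{i\pi0}$. We set $\lambda_{i\pi}=q\,[\pi\notin L_i]$, and for $\tau$ as in (2) we let $\lambda_\tau$ be the absolute value of the form of its rule. By the choice of the slopes, this is a split pair in $\RR$. By~\eqref{steps}, we can extend $\eta$ to a rational linear form $\hat\eta$ on all counters that takes the value $-\eps\eta_{i\pi0}$ on every step of every output cell $(i,\pi)$: the first $T_0$ steps determine the new coefficients, and the last one follows. Consider the affine function
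$$\textstyle\sum_\tau\lambda_\tau\beta_\tau+\eps\sum\eta_{i\pi0}\beta_{i\pi}+\hat\eta(\val(\gamma)),$$
where the second sum is over the output cells. On $\B$, it equals $\sum\lambda_\tau\beta_\tau$, possibly with an added term $\pm\langle\rho,\eta\rangle$ of a rule whose features are $1$, so it is nonnegative. On $\A$, it equals $H_\eps$, which is nonnegative by Lemma~\ref{cone}(a). So this function is valid.

Let $S(x,y)=\{\kappa:\chi_\kappa(x,y)=1\}$. If $(x,\xi)\in\A$ and $\xi$ is in the box, the value of our function is $H_{xy}(\eta[\xi])$, where
\begin{equation}\label{hxy}
H_{xy}(z)=\eps w_0(z)+\sum_{\kappa\in S(x,y)}\ \sum_{\varphi\text{ of }\kappa}|\varphi(z)|.
\end{equation}
By~\eqref{ident}, $H_{xy}$ vanishes on $Z_{S(x,y)}$.

We are ready to prove item~(III). Let $R=\xc(P,\F)+1$; we may assume that $R<2^n$. Observation~\ref{yan}(a) gives nonnegative functions $u_1,\ldots,u_R:\A\to\F$ and, for every $y$ and every $y$-box, nonnegative $\F$-valued functions $v_1,\ldots,v_R$ on the tables such that
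\begin{equation}\label{fact}
H_{xy}(\eta[\xi])=\sum_{j=1}^Ru_j(x,\xi)v_j(\eta)
\end{equation}
for all $(x,\xi)\in\A$ with $\xi$ in the box. Fix $j$ and $x$. Let $X$ be the set of those $\xi\in\Xi$ in the box for which $u_j(x,\xi)>0$, and let $Y$ be the support of $v_j$. Since all terms of~\eqref{fact} are nonnegative, the triple $(X,Y,Z_{S(x,y)})$ is avoiding. There are $2^kR\leqslant4^k$ such triples.

We apply Lemma~\ref{lift} for every $y$ and every $y$-box. The total density of the exceptional points in $\Pi^m$ is at most $2\cdot8^kq^{-4k}<q^{-3k}$. So we can fix $\xi\in\Xi$ that is not exceptional for any $y$, and we write $u_j(x)=u_j(x,\xi)$. For every $y$, applying the operator $v\mapsto\bar v$ to~\eqref{fact} gives functions $\bar v_{jy}$ of degree at most $d$ such that
\begin{equation}\label{low}
H_{xy}=\sum_ju_j(x)\bar v_{jy}\qquad\text{for all }x.
\end{equation}
If $u_j(x)\neq0$, then $\bar v_{jy}$ vanishes on $Z_{S(x,y)}^I$ for some $I$ with $|I|\leqslant d$. By Lemma~\ref{design}, the vector $D(\bar v_{jy})$ is then a combination of at most $d$ vectors $\ell_\kappa$ with $\kappa\in S(x,y)$. By Lemma~\ref{switch}(c), a representation with at most $d$ terms is unique, so it is the same for all such $x$. Discarding the indices $j$ with $u_j\equiv0$, we can thus write
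$$D(\bar v_{jy})=\sum_\kappa v_{j\kappa}(y)\ell_\kappa,\qquad\text{where }u_j(x)v_{j\kappa}(y)=0\text{ whenever }\chi_\kappa(x,y)=0.$$
Also, Lemma~\ref{design} with $S=\{\kappa\}$ shows that $D(|\varphi|)$ is a multiple of $\ell_\kappa$ for every local form $\varphi$ of $\kappa$. Let $o_\kappa\ell_\kappa$ be the sum of these vectors. Applying $D$ to~\eqref{hxy} and~\eqref{low}, we see that the numbers
$$\eps^{-1}\Big(\sum_ju_j(x)v_{j\kappa}(y)-o_\kappa\chi_\kappa(x,y)\Big)\in\F$$
form a solution of~\eqref{sys} for all $x,y$. By Lemma~\ref{switch}(a), the assumptions of Lemma~\ref{rank} are satisfied with $u=(u_1,\ldots,u_R,1)$. Therefore $R+1\geqslant\Delta$, which proves item~(III) and completes the proof of Theorem~\ref{main}.

\section{Conclusion}

We have shown that a $0/1$ polytope can have a real extended formulation of polynomial size and no rational one with fewer than $2^n-2$ inequalities. In terms of matrices, the slack matrix $A$ of $P$ can be taken integral, and it satisfies
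$$\mathrm{rank}_+(A,\R)\leqslant n^{c_0},\qquad\mathrm{rank}_+(A,\Q)\geqslant2^n-2.$$
The intermediate fields give all the intermediate orders of growth, since adjoining one of the square roots $\sqrt{p_i}$ at a time halves $\Delta$.

We made no attempt to reduce $c_0$. If $r=\xc(P,\R)$, our lower bound has the form $2^{r^{\Omega(1)}}$ with a small exponent.

\begin{prob}
Do there exist $0/1$ polytopes $P$ with arbitrarily large $r=\xc(P,\R)$ and with $\xc(P,\Q)\geqslant2^{\Omega(r)}$?
\end{prob}

Our polytopes are built for the purpose, and we do not know whether the same effect occurs in the classical families. For instance, is the rational extension complexity of a matroid polytope bounded by a polynomial in its real extension complexity?

\end{document}
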